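# Far-field asymptotics of the Boltzmann and Landau equations and a Hamilton-Jacobi equation in the energy variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a localized hot spot in a gas at equilibrium. The gas obeys the nonlinear Boltzmann equation without cutoff for the potential $|x|^{-n}$, $n>1$, or the Landau-Coulomb equation ($n=1$). We prove that the largest disturbance at distance $X$ ahead of any supersonic cone is $\exp(-(C+o(1))X^{n/(n+1)})$, with an explicit constant $C$. More generally, we identify the space-time rate function. It is the value of a convex variational problem, associated with a Hamilton-Jacobi equation in position and kinetic energy. As an application, we show that kinetic Fisher-KPP fronts with these collisions advance like $\Upsilon t^{1+1/n}$ when $n>2$, and we compute $\Upsilon$.

## 1 Introduction

We study how far a localized disturbance reaches in a gas governed by
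$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad t>0,\quad x\in\mathbb R^3,\quad v\in\mathbb R^3.\tag{1.1}$$
Particles repel each other through the potential $|x|^{-n}$, $n\ge1$, and we put $s=1/n$. For $n>1$, $Q$ is the Boltzmann operator
$$Q(G,F)=\iint B\,(G'_*F'-G_*F)\,d\sigma\,dv_*,\qquad B=|v-v_*|^{1-4s}b(\theta).$$
Here $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$, $v'_*=v+v_*-v'$, and $\theta\in(0,\pi/2]$ is the deviation angle. We only use that $\theta^{2+2s}b(\theta)$ extends to a positive continuous function on $[0,\pi/2]$, with value $b_0$ at $0$. For $n=1$, $Q$ is the Landau operator
$$Q(G,F)=\nabla_v\cdot\int\frac{\Pi_{v-v_*}}{|v-v_*|}\big(G_*\nabla F-F(\nabla G)_*\big)\,dv_*,$$
where $\Pi_w$ is the orthogonal projection onto $w^\perp$.

Initially, the gas is at the equilibrium $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ outside a bounded set, and inside it the velocity tail has temperature $T\in(1,2]$. Fluid waves carry the disturbance at the speed of sound $\sqrt{5/3}$, but rare fast particles overtake them. We prove that for every $c>\sqrt{5/3}$, as $X\to\infty$,
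$$\sup_{t\ge0}\|F(t)-\mu\|_{L^2(|x|\ge ct+X)}=\exp\Big(-(C_T+o(1))\,X^{\frac n{n+1}}\Big),\tag{1.2}$$
where
$$C_T=(1+s)\,\kappa^{\frac1{1+s}}\Big(\frac{3T-2}{12\,s\,T^3}\Big)^{\frac s{1+s}},\qquad \kappa=\begin{cases}\dfrac{\pi b_0\Gamma(1-s)}{8^s s}&n>1,\\[1mm] 2&n=1.\end{cases}\tag{1.3}$$

This law comes from the regime $|v|\sim R$, $t\sim R^{1+2s}$, $|x|\sim R^{2+2s}$ with $R\to\infty$, in which the disturbance has size $e^{-R^2u}$. With $e=|v|^2/(2R^2)$, the underlying Hamilton-Jacobi equation is
$$\partial_\tau u+\sqrt{2e}\,\big(|\nabla_xu|-\mathsf H(e,\partial_eu)\big)=0,\qquad \mathsf H(e,p)=\kappa\Big(\frac{p(1-p)}{2e}\Big)^s.\tag{1.4}$$
We show that the cost of covering a distance $X$ within a time $\tau$ is
$$I_T(\tau,X)=\inf\Big\{\frac{e(0)}T+\int_0^X\mathsf L(e,\dot e)\,dy\ :\ \int_0^X\frac{dy}{\sqrt{2e(y)}}\le\tau\Big\}.\tag{1.5}$$
The infimum runs over positive $e\in C^1([0,X))$, and $\mathsf L(e,\xi)=\max_{0\le p\le1}\{p\xi+\mathsf H(e,p)\}\ge0$.

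**Connection with large deviations.** Our starting point is the work of Bouin, Calvez, Grenier and Nadin [4]. They extended the approximation of geometric optics [8] to the linear BGK equation with Gaussian velocities, and found the rate $\frac32|x|^{2/3}$. Their model is linear, preserves positivity, and resets the velocity at each collision. Here the equation is nonlinear, the collision kernel is singular, and $F-\mu$ has no sign.

**Spatial decay in kinetic theory.** Stretched exponential precursors go back to work on shock waves by Lyubarskii [17] and by Caflisch and Nicolaenko [6]. In plasmas, heat transport by fast electrons was studied formally by Gurevich and Istomin [12].

For the Cauchy problem, the Green's function method of Liu and Yu [16] was extended to cutoff potentials by Lin, Lyu, Wang and Wu [15]. Wang and Wu [21] treated the linearized Landau equation with hard and moderately soft potentials. These works give upper bounds outside a cone of large Mach number. Albritton, Bedrossian and Novack [2] proved a bound $e^{-\delta|x|^{1/2}}$ for weak Landau-Coulomb shocks, and polynomial spatial decay without cutoff is propagated in [7].

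To our knowledge, no exact rate or matching lower bound was available for (1.1). For $n>1$, the exponent in (1.2) also appears to be new.

**Organization of the paper.** The rest of this section contains heuristics and statements. Section 2 analyses collisions at large velocities, and Section 3 solves (1.5). Sections 4 and 5 prove the upper and lower bounds. Section 6 treats accelerated fronts. Appendix A shows that our hypotheses hold for small data.

**Notations.** We set
$$E=|v|^2/2,\qquad a=1-2s\in[-1,1),\qquad D=\partial_t+v\cdot\nabla_x,\qquad g=F-\mu=g_+-g_-.$$
The time and space scales are thus $R^{2-a}$ and $R^{3-a}$. The letter $e$ without an exponent denotes the rescaled energy $E/R^2$. Primes and stars on functions denote evaluation at $v'$, $v_*$, $v'_*$. The norm $L^2(|x|\ge X)$ includes integration over all $v$.

### 1.1 Informal description of the dynamics

A particle of speed $R$ receives kicks of size $\ell$ at a rate proportional to $R^a\ell^{-1-2s}d\ell$. Each kick is almost orthogonal to the velocity. It changes the energy by a Gaussian variable with mean $-\ell^2/2$ and variance $\ell^2$. The Laplace exponent of the energy is therefore proportional to
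$$R^a\int_0^\infty\big(e^{-p(1-p)\ell^2/2}-1\big)\ell^{-1-2s}d\ell=-\mathrm{const}\cdot R^a\big(p(1-p)\big)^s.$$
During a time $R^{2-a}$, the direction diffuses by an amount of order one. Keeping it fixed costs nothing at the exponential scale $R^2$, which explains the term $|\nabla_xu|$ in (1.4). Finally, $e(0)/T$ is the cost of finding the particle in the initial tail.

### 1.2 The class of solutions

**Definition 1.1 (Hot spot).** Let $T\in(1,2]$. A global classical solution $F=\mu+g\ge0$ of (1.1) is a *hot spot of temperature $T$* if, for some constant $K$:

- **(H1)** $\|\langle v\rangle^{20}e^{E/2}\partial^\alpha_{x,v}g(t)\|_{L^2\cap L^\infty(\mathbb R^6)}\le K(1+t)^{-2/3}$ for $|\alpha|\le2$;
- **(H2)** $F\le Ke^{-E/T}$;
- **(H3)** $g(0,x,v)=0$ for $|x|\ge K$;
- **(H4)** $g(0,x,v)\ge e^{-E/T-o(E)}$ as $|v|\to\infty$, uniformly for $x$ in some ball.

The constant $K$ need not be small. For small data, (H1) and (H2) are automatic.

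**Proposition 1.2.** Let $n\ge1$ and $T\in(1,2]$. There are $N$ and $\varepsilon_0>0$ with the following property. If $\mu+g_0\ge0$, $g_0=0$ for $|x|\ge1$, and
$$\|\langle v\rangle^Ne^{E/2}g_0\|_{H^N(\mathbb R^6)}+\|e^{E/T}g_0\|_{\infty}\le\varepsilon_0,$$
then (1.1) has a global solution with datum $\mu+g_0$ that satisfies (H1)–(H3).

For example, $g_0=\varepsilon\chi(x)\langle v\rangle^{-N-2}e^{-E/T}$ produces a hot spot when $\chi\ge0$ is a bump function and $\varepsilon$ is small. If $T<2$, the polynomial factor can be dropped.

### 1.3 Statement of the main results

**Theorem 1.3 (Geometric optics).** Let $n\ge1$ and let $F$ be a hot spot of temperature $T$. For all $\tau,X>0$,
$$\lim_{R\to\infty}-\frac1{R^2}\log\ \sup_{t\le R^{1+2s}\tau}\|F(t)-\mu\|_{L^2(|x|\ge R^{2+2s}X)}=I_T(\tau,X).$$

**Theorem 1.4 (Far field).** Under the same assumptions, (1.2) holds for every $c>\sqrt{5/3}$.

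In both theorems, the upper bound on $F-\mu$ uses only (H1)–(H3).

To compute $I_T$, take $k>0$ and $\lambda\ge0$. For $0<p\le1/T$, let $\hat e(p)$ be the solution of
$$\mathcal H(e,p):=\frac\lambda{\sqrt{2e}}+\mathsf H(e,p)=k,\qquad\text{and set}\qquad S(k,\lambda)=\int_0^{1/T}\hat e(p)\,dp.$$

**Theorem 1.5 (The rate function).** We have
$$I_T(\tau,X)=\max_{\lambda\ge0}\,\min_{k>0}\,\{kX-\lambda\tau+S(k,\lambda)\}.$$
There is $\tau_*>0$ such that $I_T(\tau,X)=C_TX^{n/(n+1)}$ whenever $\tau\ge\tau_*X^{(n+2)/(2n+2)}$.

### 1.4 Discussion

In [4], optimal trajectories have piecewise constant velocity. Here they are smooth and involve a diverging number of collisions. When $T<2$, the particle first gains energy from the gas and then slows down.

Grazing collisions change the exponent. For Maxwell molecules ($n=4$) it is $4/5$, against $2/3$ for the BGK model, although in both cases the collision rate is independent of the speed.

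Our theorems concern the spatial rate function. We do not claim that $-R^{-2}\log|g|$ converges at every point of phase space, since $g$ may change sign. The hypothesis $T>1$ is what rules out cancellation along the optimal trajectory.

### 1.5 Accelerated fronts in reaction-transport equations

We replace the BGK operator by $Q(\mu,\cdot)$ in the kinetic Fisher-KPP equation of [4, 5]:
$$\partial_tf+v_1\partial_xf=Q(\mu,f)+r\rho\,(\mu-f),\qquad\rho=\int f\,dv,\qquad f(0)=\mathbf 1_{x\le0}\,\mu.\tag{1.6}$$
Here $x\in\mathbb R$, $v\in\mathbb R^3$ and $r>0$. We consider weak solutions with $0\le f\le\mu$ that are nonincreasing in $x$, as produced by monotone iteration in Duhamel's formula.

**Theorem 1.6 (Rate of acceleration).** Let $n>2$ and
$$\Upsilon=\frac{(12s)^s}\kappa\Big(\frac r{1+s}\Big)^{1+s}.$$
As $t\to\infty$, $\rho(t,\xi t^{1+1/n})$ tends to $1$ if $\xi<\Upsilon$, and to $0$ if $\xi>\Upsilon$.

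## 2 The collision operator at large velocities

In a collision, put $V=|v-v_*|$, $z=v'-v$ and $\ell=|z|=V\sin(\theta/2)$. Then
$$z=-\frac{\ell^2}{V^2}(v-v_*)+\ell\sqrt{1-\frac{\ell^2}{V^2}}\;\omega,\qquad \Delta:=E'-E=E_*-E'_*=v_*\cdot z-\frac{\ell^2}2,\tag{2.1}$$
where $\omega$ is a unit vector orthogonal to $v-v_*$. Let $\mathbb E$ denote the average over $\omega$. The adjoint of $Q(G,\cdot)$ is
$$\mathcal L_G\varphi=\iint BG_*(\varphi'-\varphi)=\int G_*V^a\int_0^\infty\mathbb E[\varphi(v+z)-\varphi(v)]\,m(\ell/V)\frac{d\ell}{\ell^{1+2s}}\,dv_*.\tag{2.2}$$
The function $m$ is bounded and continuous at $0$, with $m(0)=2^{1-2s}\pi b_0$.

Carleman's change of variables $u=v'_*$ and the cancellation lemma [3, 18] give
$$Q(G,\varphi)=\int G(u)|v-u|^a\int_0^{|v-u|}\mathbb E[\varphi(v+\ell\omega)-\varphi(v)]\,\tilde m\,\frac{d\ell}{\ell^{1+2s}}\,du+\varphi\,(\Sigma*G).\tag{2.3}$$
Now $\omega\perp v-u$, the factor $\tilde m=\tilde m(\ell/|v-u|)\ge0$ is bounded, and $\Sigma$ is a positive multiple of $|\cdot|^{1-4s}$. The first term is $\iint BG'_*(\varphi'-\varphi)$.

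For $n=1$, (2.2) and (2.3) hold with $\Sigma=8\pi\delta_0$, once each weighted integral in $\ell$ is replaced by $4\lim_{\ell\to0}\ell^{-2}(\cdots)$. With this convention, all computations below include the Landau equation.

A jump is *short* if $\ell\le1$ and *long* otherwise. For $n=1$ there are no long jumps. We denote the contribution of short jumps by $\mathcal L^\flat$ and $Q^\flat$. Since $\iint_{\ell>1}B(|G_*|+|G'_*|)\le C|\cdot|^a*|G|$,
$$Q^\flat(G,\varphi)=\iint_{\ell\le1}BG'_*(\varphi'-\varphi)+\varphi\,\big(\Sigma*G+O(|\cdot|^a*|G|)\big).\tag{2.4}$$
In this section, $\Phi$ is a function of $E$, and $0<\eta\le p_0<1$.

**Lemma 2.1.** Let $|\Phi_E|,|\Phi_{EE}|\le1$ and $|G|\le e^{-\eta E}$.

1. We have $|e^{-\Phi}\mathcal L^\flat_Ge^\Phi|+|e^\Phi Q^\flat(G,e^{-\Phi})|\le C\langle v\rangle^a$.
2. If $|G_*|e^{\Phi'-\Phi}\le e^{-\eta E'_*}$ in every collision, then $|e^\Phi Q(G,e^{-\Phi})|\le C\langle v\rangle^a$.
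3. If $\eta\le\Phi_E\le p_0$ and $|G|\le\langle v\rangle^{-20}e^{-p_0E}$, then the bound in 1 holds for the full operators, and
$$|G_*|\,e^{\Phi'-\Phi}\le\langle v_*\rangle^{-20}e^{-\eta E'_*}.\tag{2.5}$$

*Proof.* For $\ell\le1$, (2.1) gives $|\Delta|\le\ell(1+|v_*|)$ and $|\mathbb E\Delta|\le\ell^2(1+|v_*|/V)$. By Taylor's formula,
$$|\mathbb E[e^{\Phi'-\Phi}-1]|\le C\ell^2(1+V^{-1})e^{2|v_*|}.\tag{2.6}$$
As $a-1\ge-2$, integration in (2.2) yields $C\langle v\rangle^a$. In (2.3) the energy increment is $\ell\,u\cdot\omega+\ell^2/2$, and the same argument applies. With (2.4), this proves 1.

For 2, apply the hypothesis to the reversed collision. The long jumps then contribute at most $2\iint_{\ell>1}Be^{-\eta E_*}\le C\langle v\rangle^a$.

For 3, use $\Phi'-\Phi\le p_0\Delta$ if $\Delta\ge0$, and $\Phi'-\Phi\le\eta\Delta$ otherwise. Since $\Delta=E_*-E'_*$, this gives (2.5). That bound controls the long jumps in $\mathcal L_G$, and it implies the hypothesis of 2. ∎

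**Lemma 2.2 (Recoil).** Let $\Phi$ be Lipschitz with $\eta\le\Phi_E\le p_0$, and let $|\partial^\alpha\varphi|\le\langle v\rangle^{-20}e^{-p_0E}$ for $|\alpha|\le2$. Then, for $q=2$ and $q=\infty$,
$$\|\langle v\rangle^4e^\Phi Q(G,\varphi)\|_{L^q_v}\le C\|\langle v\rangle^{-4}e^\Phi G\|_{L^q_v}.$$

*Proof.* The inner integral in (2.3) is at most $C\sup\langle v'\rangle^{-20}e^{-p_0E'}$. The supremum is over $v'=v+z$ with $z\perp v-u$ and $|z|\le|v-u|$. Such points satisfy
$$|v|^2\le|u|^2+|v'|^2,\qquad |v-v'|\le|u-v'|/\sqrt2.$$
Write $\Phi_u=\Phi(|u|^2/2)$. If $|v'|\le|u|/20$, then $|v|\le0.8|u|$, so $e^{\Phi-\Phi_u}\le e^{-\eta|u|^2/6}$. Otherwise $|u|+|v|\le C|v'|$ and $e^{\Phi-\Phi_u-p_0E'}\le1$.

Hence the map $e^\Phi G\mapsto e^\Phi Q(G,\varphi)$ has a kernel bounded by
$$C\langle u\rangle^{-10}\langle v\rangle^{-10}\big(|v-u|^a+\Sigma(v-u)\big).$$
Schur's test concludes the proof. ∎

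For $0<p<1$ and $\xi\in\mathbb R^3$, define
$$\Lambda(p,\xi)=m(0)\int_0^\infty\Big(e^{-p(1-p)\ell^2/2}\int_0^{2\pi}e^{\ell|\xi|\cos\phi}\frac{d\phi}{2\pi}-1\Big)\frac{d\ell}{\ell^{1+2s}}.$$
For $n=1$ this means $\Lambda=|\xi|^2-2p(1-p)$. In all cases $\Lambda$ is smooth, and
$$\Lambda(p,0)=-\kappa\big(p(1-p)\big)^s,\qquad\nabla_\xi\Lambda=d(p,|\xi|)\,\xi\quad\text{with }d\ge d_0>0.\tag{2.7}$$
In particular, $|v|^a\Lambda(p,0)=-R^a\sqrt{2e}\,\mathsf H(e,p)$.

**Lemma 2.3 (The Hamiltonian).** Let $\eta\le\Phi_E\le1-\eta$ and $|\xi|\le2$. Uniformly as $|v|\to\infty$ and $\|\Phi_{EE}\|_\infty\to0$,
$$e^{-\Phi-\xi\cdot v}\mathcal L_\mu e^{\Phi+\xi\cdot v}=|v|^a\big(\Lambda(\Phi_E,\Pi_v\xi)+o(1)\big),\qquad e^\Phi Q(\mu,e^{-\Phi})=|v|^a\big(\Lambda(\Phi_E,0)+o(1)\big).$$

*Proof.* We may assume that $v/|v|$ and $\xi$ converge, and that $\Phi_E(E)\to p$. We apply dominated convergence in (2.2).

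Short jumps are dominated as in (2.6). For long jumps, the proof of (2.5) gives $\mu_*e^{\Phi'-\Phi}\le e^{-\eta(E_*+E'_*)}$, while $\ell^2\le4(E_*+E'_*)$. The region $V\le|v|/2$ is negligible, because $|v_*|\ge|v|/2$ there. Elsewhere, $(V/|v|)^a(1+V^{-1})\le C\langle v_*\rangle$.

In the limit, $z=\ell\omega$ with $\omega\perp v$, and $\int\mu_*e^{p\Delta}dv_*=e^{-p(1-p)\ell^2/2}$. This proves the first formula. The second is the first one applied to $E-\Phi$, since $Q(\mu,\mu\varphi)=\mu\mathcal L_\mu\varphi$. ∎

Finally, we record an identity of Agmon type [1]. Let $\mathcal J\varphi=\iint B\,\mathcal G\,(\varphi'-\varphi)$ with $\mathcal G=\mathcal G(v_*,\ell)\ge0$, and let
$$U=\tfrac12\big(e^{-\Phi}\mathcal Je^\Phi+e^\Phi\mathcal J^*e^{-\Phi}\big).$$
Expanding the square shows that
$$\mathsf q[h]:=\int h\,e^\Phi\mathcal J^*(e^{-\Phi}h)\,dv=\int Uh^2\,dv-\frac12\iiint B\,\mathcal G\,e^{\Phi'-\Phi}(h'-h)^2.\tag{2.8}$$
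The cross term between $h_+$ and $h_-$ in this form is nonnegative. Therefore
$$-\int h_-\,e^\Phi\mathcal J^*(e^{-\Phi}h)\,dv\le\int Uh_-^2\,dv.\tag{2.9}$$
For the decaying $C^2$ functions used below, both formulas are justified by removing an angular cutoff, or by integration by parts if $n=1$.

## 3 The variational formula

*Proof of Theorem 1.5.* The function $\mathcal H$ is concave in $p$, and convex and decreasing in $e$. It satisfies $\frac s2\mathcal H\le e|\mathcal H_e|\le\mathcal H$. Evaluating $\mathcal H_e$ at $(\hat e(p),p)$, define the finite quantities
$$\mathcal X=\int_0^{1/T}\frac{dp}{|\mathcal H_e|},\qquad\mathcal T=\int_0^{1/T}\frac{dp}{\sqrt{2\hat e}\,|\mathcal H_e|}.$$

**Step 1: Lower bound on $I_T$.** Fix $\lambda\ge0$. The function $k\mapsto kX+S$ is convex, has derivative $X-\mathcal X$, and tends to infinity at both ends of $(0,\infty)$. Let $k$ be a minimum point, so that $\mathcal X=X$, and put $J=kX+S$.

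Solve $\dot p=\mathcal H_e(\hat e(p),p)$ with $p(0)=1/T$. Then $p(y)$ decreases to $0$ at $y=X$. Set $\bar e(y)=\hat e(p(y))$ and
$$\psi_0(y,e)=ky+p(y)\,e+\int_{p(y)}^{1/T}\hat e.$$
We have $\psi_0(0,e)=e/T$ and $\psi_0(X,e)=J$. By convexity in $e$,
$$\partial_y\psi_0=k+\mathcal H_e(\bar e,p)(e-\bar e)\le\min\{\mathcal H(e,\partial_e\psi_0),\,2k\}.\tag{3.1}$$
Along any admissible path, $\frac d{dy}\psi_0(y,e(y))\le\lambda(2e)^{-1/2}+\mathsf L(e,\dot e)$. Integration gives $I_T\ge J-\lambda\tau$.

**Step 2: The optimal path.** Differentiating $\mathcal H(\bar e,p)=k$ gives $\dot{\bar e}=-\mathsf H_p(\bar e,p)$. Thus $p$ realizes the maximum defining $\mathsf L(\bar e,\dot{\bar e})$. Put
$$\bar\tau(y)=\int_0^y(2\bar e)^{-1/2},\qquad A(y)=\psi_0(y,\bar e(y))-\lambda\bar\tau(y).$$
Then
$$A(0)=\bar e(0)/T,\qquad\dot A=p\,\dot{\bar e}+\mathsf H(\bar e,p)=\mathsf L(\bar e,\dot{\bar e})\ge0,\qquad A(X)=J-\lambda\mathcal T.\tag{3.2}$$
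Hence $I_T=J-\lambda\tau=A(X)$, provided that $\mathcal T\le\tau$ and $\lambda(\tau-\mathcal T)=0$.

**Step 3: Choice of $\lambda$.** The substitution $(k,\lambda)\to(\theta^{-2s}k,\theta^a\lambda)$ multiplies $\hat e$, $\mathcal T$, $\mathcal X$ by $\theta^2$, $\theta^{2-a}$, $\theta^{3-a}$. It preserves the ratio $\mathcal T/\mathcal X^{(2-a)/(3-a)}$.

For $k=1$, this ratio is continuous in $\lambda\ge0$. Call $\tau_*$ its value at $\lambda=0$. It tends to $0$ as $\lambda\to\infty$, because $\mathcal T\asymp\lambda$, $\mathcal X\asymp\lambda^2$ and $\frac{2-a}{3-a}>\frac12$. So if $\tau<\tau_*X^{(2-a)/(3-a)}$, we can achieve $(\mathcal T,\mathcal X)=(\tau,X)$.

Otherwise we take $\lambda=0$. Then $2\hat e=(\kappa/k)^{1/s}p(1-p)$ and $|\mathcal H_e|=sk/\hat e$, so
$$skX=S=\Big(\frac\kappa k\Big)^{1/s}\frac{3T-2}{12T^3},\qquad J=(1+s)kX=C_TX^{1/(1+s)}.\qquad∎$$

Replacing a path $e(y)$ by $\theta^2e(y/\theta)$ in (1.5) also shows that
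$$I_T(\tau,\theta X)\le\theta^2I_T(\tau,X)\qquad(\theta\ge1).\tag{3.3}$$

From now on, $k,\lambda,J,p,\bar e,\bar\tau,A$ are the optimal objects for a given $(\tau,X)$. We turn $\psi_0$ into a smooth strict subsolution of (1.4).

**Lemma 3.1 (Weights).** Let $\varepsilon>0$ and $e_\infty=4J+12$. There are $\eta>0$ and $p_0\in[1/2,1/T]$, with $p_0<1/T$ if $T<2$, such that the following holds. For every small $\delta>0$, there is a smooth function $\psi$ on $\mathbb R\times[0,\infty)$, with bounded derivatives, satisfying:

- **(W1)** $0\le\psi_y\le2k$ and $\eta\le\psi_e\le p_0$. Moreover $\psi_e=\frac12$ for $e\le2\delta$, and $\psi_y=0$ for $y\ge X+1$.
- **(W2)** $\psi_y\le\mathcal H(e,\psi_e)-\eta$ for $e\le e_\infty$, and $\psi\le e/2-2$ for $e\ge e_\infty$.
- **(W3)** $\psi(0,0)\le\varepsilon$, $\psi(X,0)\ge J-\varepsilon$, and $\psi(y,\bar e(y))\ge A(y)+\lambda\bar\tau(y)-\varepsilon$.

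*Proof.* Let
$$\psi_1(y,e)=\min\Big\{J,\ \max_{0\le \tilde y\le\min(y_+,X)}\psi_0(\tilde y,e)\Big\}.$$
By (3.1), $\psi_1$ is Lipschitz, with $0\le\partial_y\psi_1\le2k$ and $0\le\partial_e\psi_1\le1/T$. Almost everywhere, either $\partial_y\psi_1=0$ or $\nabla\psi_1=\nabla\psi_0$. Hence $\partial_y\psi_1\le\mathcal H(e,\partial_e\psi_1)$ almost everywhere. By (3.2), $\psi_1$ satisfies (W3) with $\varepsilon=0$.

Let $\tilde\psi_1$ be a mollification of $\psi_1$, one-sided in $e$. For a small $\theta>0$, set $\psi_2=(1-\theta)\tilde\psi_1+\theta e/4$. Its slope in $e$ lies in $[\theta/4,p_0]$, where $p_0=\max\{\frac12,\frac{1-\theta}T+\frac\theta4\}$.

Choose $e_0>0$ so that $\mathsf H(e,p)\ge2k+1$ for $e\le e_0$ and all such slopes. On $[e_0,e_\infty]$, concavity in $p$ and Jensen's inequality give
$$\partial_y\psi_2\le\mathcal H(e,\partial_e\psi_2)-\theta\,\mathcal H(e,1/4)+o(1)$$
as the width of the mollifier tends to $0$. Thus $\psi_2$ satisfies (W2) for some $\eta>0$.

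Finally, let $4\delta\le e_0$. Take a smooth $\vartheta$ with $0\le\vartheta_e\le1$, equal to $3\delta$ on $[0,2\delta]$ and to $e$ on $[4\delta,\infty)$. Set
$$\psi(y,e)=\psi_2(y,\vartheta(e))+\tfrac12\big(e-\vartheta(e)\big).$$
This only changes the region $e\le e_0$, where (W2) follows from the bounds on the slopes. The errors in (W3) are small with $\theta$, $\delta$ and the width of the mollifier. ∎

## 4 The upper bound

Fix $c>\sqrt{5/3}$ and set
$$\Phi=R^2\psi\Big(\frac{|x|-ct}{R^{3-a}},\frac E{R^2}\Big)-\lambda R^at,\qquad h=e^\Phi g.$$
At low energies, $e^\Phi$ is proportional to $\mu^{-1/2}$, so the linearized H-theorem applies. At high energies we use (W2).

**Proposition 4.1.** Assume (H1)–(H3), and let $\delta$ be small. For every fixed $N$, we have $\|h(t)\|_2\le e^{(\varepsilon+o(1))R^2}$ as $R\to\infty$, uniformly for $t\le NR^{3-a}$.

*Proof.* We have $Dg=Q(F,g)+Q(g,\mu)$. Let $\mathsf q$ be the form (2.8) for $\mathcal J=\mathcal L_F$, and let $\mathsf k[h]=\int he^\Phi Q(e^{-\Phi}h,\mu)\,dv$. Then
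$$\frac12\frac d{dt}\|h\|_2^2=\int\Big(\int(D\Phi)h^2dv+\mathsf q[h]+\mathsf k[h]\Big)dx.$$
By (H1) and (H2), the quantity $\varpi(t)=\sup\langle v\rangle^{20}e^{p_0E}|g(t)|$ is bounded and tends to $0$. By (W2) and (H1),
$$\iint_{e\ge e_\infty}\langle v\rangle h^2\le C.\tag{4.1}$$

**Step 1: Localization in energy.** Take smooth functions of $e$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $e\le\delta$ and $\chi_1=0$ for $e\ge2\delta$. Put $h_j=\chi_jh$. By (2.8),
$$\mathsf q[h]-\mathsf q[h_1]-\mathsf q[h_2]=\frac12\iiint BF_*e^{\Phi'-\Phi}\,hh'\sum_j(\chi_j'-\chi_j)^2.$$
The sum is at most $CR^{-4}\Delta^2$, and $|\Delta|\le C\min(1,\ell)\langle v_*\rangle^2\langle v'_*\rangle^2$. By (2.5),
$$F_*e^{\Phi'-\Phi}\Delta^2\le C\min(1,\ell^2)\langle v_*\rangle^{-16}\langle v'_*\rangle^{-16}.$$
This bound is invariant under reversal of the collision. So the localization error is at most $CR^{-4}\int\langle v\rangle^ah^2dv$. By (4.1), its integral in $x$ is at most $CR^{-3}\|h\|_2^2+C$.

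Since $h-h_1$ is supported in $e\ge\delta$, Lemma 2.2 gives $|\mathsf k[h]-\mathsf k[h_1]|\le CR^{-4}\int h^2dv$.

**Step 2: Fast particles.** By (2.8), $\mathsf q[h_2]\le\int Uh_2^2$. On $\delta\le e\le e_\infty$, apply Lemma 2.3 to $\mu$ and Lemma 2.1 to $g$:
$$D\Phi+U\le R^a\Big(\sqrt{2e}\,\big(\psi_y-\mathcal H(e,\psi_e)\big)+o(1)+C\varpi(t)\Big).\tag{4.2}$$
By (W2), this is at most $CR^a\mathbf 1_{t\le t_0}$, for some $t_0$ independent of $R$. For $e\ge e_\infty$ we use $D\Phi+U\le C\langle v\rangle$ and (4.1).

**Step 3: Slow particles.** Let $L\varphi=-\mu^{-1/2}\big(Q(\mu,\mu^{1/2}\varphi)+Q(\mu^{1/2}\varphi,\mu)\big)$. Since $\psi_e=\frac12$ on the support of $h_1$,
$$\mathsf q[h_1]+\mathsf k[h_1]=-(Lh_1,h_1)+\int h_1e^\Phi Q(g,\chi_1g)\,dv.$$
Apply Lemma 2.2 with the weight that has slope $\min(\Phi_E,\frac12)$ and agrees with $\Phi$ for $e\le2\delta$. By (H1), the last integral is at most $C(1+t)^{-2/3}\int h^2dv$.

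Let $P$ be the orthogonal projection onto $\mu^{1/2}\operatorname{span}(1,v,|v|^2)$, and put $\mathcal N=\|\langle v\rangle^{a/2}(1-P)h_1\|_{L^2_v}$. The coercivity estimates of [10, 11] state that $(Lh_1,h_1)\ge c_0\mathcal N^2$ for some $c_0>0$.

The largest eigenvalue of $Pv_1P$ is $\sqrt{5/3}$. Let $\tilde v=(v\cdot x/|x|)\mathbf 1_{e\le2\delta}$, so that $|\tilde v|\le C\delta^sR^{1-a}\langle v\rangle^a$ for large $R$. Expanding $h_1=Ph_1+(1-P)h_1$ gives
$$\int\tilde v\,h_1^2\le\big(\sqrt{5/3}+o(1)\big)\|Ph_1\|^2+C\|Ph_1\|\,\mathcal N+C\delta^sR^{1-a}\mathcal N^2,$$
with $C$ independent of $\delta$. On the support of $h_1$, we have $D\Phi\le R^{a-1}\psi_y(\tilde v-c)$, and $\psi_y\in[0,2k]$ does not depend on $v$. As $c>\sqrt{5/3}$, Young's inequality gives
$$\int(D\Phi)h_1^2\,dv\le Ck\,(R^{a-1}+\delta^s)\,\mathcal N^2\le(Lh_1,h_1)$$
for small $\delta$ and large $R$.

**Step 4: Conclusion.** Altogether,
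$$\frac d{dt}\|h\|_2^2\le C\big(R^{-3}+(1+t)^{-2/3}+R^a\mathbf 1_{t\le t_0}\big)\|h\|_2^2+C.$$
Since $3-a\le4$, the coefficient has integral $O(R^{4/3})$ over $[0,NR^{3-a}]$. On the support of $g(0)$, we have $\Phi\le(\varepsilon+o(1))R^2+p_0E$ by (W1) and (W3). Gronwall's lemma finishes the proof. ∎

*Upper bound in Theorem 1.3.* For $t\le R^{2-a}\tau$ we have $ct=o(R^{3-a})$. On $|x|\ge R^{3-a}X$, (W3) then gives $\Phi\ge(J-\lambda\tau-\varepsilon-o(1))R^2$. Since $J-\lambda\tau=I_T(\tau,X)$, it remains to let $\varepsilon\to0$. ∎

*Upper bound in Theorem 1.4.* Use the weight for the point $(\tau_*,1)$, so that $\lambda=0$ and $J=C_T$, with a speed $\tilde c\in(\sqrt{5/3},c)$. Given $t$ and $X$, define $R$ by $R^{3-a}=X+(c-\tilde c)t$.

Then $t\le R^{3-a}/(c-\tilde c)$ and $R^2\ge X^{n/(n+1)}$. On $|x|\ge ct+X$ we have $\Phi\ge(C_T-\varepsilon)R^2$. Proposition 4.1 gives the bound, uniformly in $t$. ∎

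## 5 The lower bound

Fix $(\tau,X)$ and $Y<X$. We first show that $g_-$ is exponentially smaller than the expected size of $g$ along the optimal path. We then follow the positive part with a test function supported near that path.

### 5.1 The negative part

Define
$$\mathcal G=\min(F_*,\mu_*)+(g_+)_*\mathbf 1_{\ell\le1},\qquad\mathcal M\varphi=\iint B\,\mathcal G\,(\varphi'-\varphi),\qquad\nu=\iint_{\ell>1}B\,(g_+)_*.$$
Thus $\mathcal M$ omits the long jumps caused by the hot tail.

**Lemma 5.1.** Pointwise,
$$Dg\ge\mathcal M^*g-\nu g-Q(g_-,\mu)-C\mu\,(|\cdot|^a*g_+).\tag{5.1}$$

*Proof.* Write $F=(\mu-g_-)+g_+$ in the first argument of $Q(F,F)$. Discard the gain term of the long jumps against $g_+$, which is nonnegative. This yields
$$Q(F,F)\ge\mathcal M^*g-Q(g_-,\mu)+Q^\flat(g_+,\mu)-\nu(g+\mu).$$
We have $\nu\le C|\cdot|^a*g_+$. By Jensen's inequality, $\mathbb E\,\mu(v+\ell\omega)\ge(1-\ell^2/2)\mu(v)$. Since $\Sigma\ge0$, (2.4) gives $Q^\flat(g_+,\mu)\ge-C\mu\,(|\cdot|^a*g_+)$. ∎

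By (H1), $0\le\mathcal G\le\mu_*+Ke^{-E_*/2}\mathbf 1_{\ell\le1}$, and $\mathcal G\to\mu_*$ uniformly as $t\to\infty$. This has two consequences for all weights with $\eta\le\Phi_E\le1-\eta$, including slopes above $1/T$:

- The bound in part 1 of Lemma 2.1 holds for $\mathcal M$ and $\mathcal M^*$.
- Lemma 2.3 holds for $\mathcal M$ and $\mathcal M^*$ if, in addition, $t\to\infty$. For $\mathcal M$, the same dominated convergence applies. For $\mathcal M^*$, apply Lemma 2.1 to $Q^\flat(g_+,\cdot)$ and $Q(g_-,\cdot)$, using $g_-\le\min(\mu,\|g\|_\infty)$.

We also have $0\le\nu\le C(1+t)^{-2/3}\langle v\rangle^a$.

We use the larger slopes to improve the weight. Let $\beta=(1-1/T)/2$. Choose $e_1\in(0,1)$ such that $2e_1\le\min_{[0,Y]}\bar e$ and $\mathsf H(2e_1,\beta)\ge2k+1$. **These constants do not depend on $\varepsilon$.**

Let $\zeta$ be smooth with $0\le\zeta_e\le1$, equal to $e$ on $[0,e_1]$ and constant on $[2e_1,\infty)$. Put
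$$W=\exp\big(\Phi+\beta R^2\zeta(e)\big).$$
The slope of $\psi+\beta\zeta$ lies in $[\eta,1-\beta]$. This function still satisfies the first inequality in (W2). Indeed, for $e\le2e_1$ that inequality holds for both slopes $\psi_e$ and $\psi_e+\beta$, and $\mathcal H$ is concave in $p$. Also, $W\le e^{E/2}$ for $e\ge e_\infty$.

Let $\Phi_0$ be the value of $\Phi$ at $v=0$. We have $W\mu\le e^{\Phi_0-\beta E}$ and $e^{\Phi_0}g_+\le e^{-\eta E}|h|$. Since $|\cdot|^a$ is locally square integrable,
$$\|W\mu\,(|\cdot|^a*g_+)\|_2\le C\|h\|_2.\tag{5.2}$$

**Proposition 5.2.** For small $\delta\le\varepsilon$ and $t\le R^{2-a}\tau$, we have $\|Wg_-(t)\|_2\le e^{(2\varepsilon+o(1))R^2}$.

*Proof.* Let $\tilde h=Wg_-$. Multiply (5.1) by $-W^2g_-$, and use (2.9) with $\mathcal J=\mathcal M$ and the weight $W$. With Lemma 2.2 and (5.2), we obtain
$$\frac12\frac d{dt}\|\tilde h\|_2^2\le\iint\big(D\log W+U+C\langle v\rangle^{-8}\big)\tilde h^2+C\|\tilde h\|_2\|h\|_2.$$
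The bracket is everywhere at most $C\langle v\rangle$. We distinguish three regions:

- For $\delta\le e\le e_\infty$, the bracket is at most $CR^a\mathbf 1_{t\le t_0}+CR^{-8}$, as in (4.2).
- The region $e\ge e_\infty$ contributes $O(1)$, by (H1).
- For $e\le\delta$, we use $\tilde h\le e^{\delta R^2}|h|$.

Therefore
$$\frac d{dt}\|\tilde h\|_2^2\le C\big(R^a\mathbf 1_{t\le t_0}+R^{-8}\big)\|\tilde h\|_2^2+CR^8e^{2\delta R^2}\|h\|_2^2+C.$$
Initially $g_-\le\mu\mathbf 1_{|x|\le K}$, so $\|\tilde h(0)\|_2\le e^{(\varepsilon+o(1))R^2}$. We conclude by Proposition 4.1 and Gronwall's lemma. ∎

### 5.2 A test function along the optimal path

Let $t_1=R^{2-a}\bar\tau(Y)$. For $t\le t_1$, define $\bar y(t)$ by $t=R^{2-a}\bar\tau(\bar y)$, and evaluate $\bar e$, $p$ and $A$ at $\bar y(t)$. Then $\bar e$ and $p$ stay in compact subsets of $(0,\infty)$ and $(0,1)$. Write $\mathbf i=(1,0,0)$ and $\mathbf x=x/R^{3-a}$.

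**Lemma 5.3.** Let $\varepsilon>0$. For large $R$, there is a function $\Psi\ge0$ on $[0,t_1]\times\mathbb R^6$, Lipschitz in $t$ and $C^2$ in $(x,v)$, such that:

1. $(D+\mathcal M-\nu)\Psi\ge0$.
2. $\Psi(t)$ is supported in $\{|\mathbf x-\bar y\,\mathbf i|\le\varepsilon,\ |e-\bar e|\le\varepsilon\}$. Moreover $\Psi$, $D\Psi$, $\nabla_v\Psi$ and $\nabla_v^2\Psi$ are bounded by $e^{(A+\varepsilon)R^2}$.
3. $\Psi(0,x,v)\ge e^{(A(0)-o(1))R^2}$ for bounded $x$ and $|v-R\sqrt{2\bar e(0)}\,\mathbf i|\le1$.

*Proof.* Let $\varrho>0$ be small. Constants denoted by $C$ do not depend on $\varrho$. With $w=v/R$ and $w_\perp=(w_2,w_3)$, set
$$Z=|\mathbf x-\bar y\,\mathbf i|^2+(e-\bar e)^2+\phi^3+(-w_1)_+^3,\qquad\phi=\big(|w_\perp|/\varrho-1\big)_+.$$
We work on $\{Z\le\varrho\}$. There $|w_\perp|\le2\varrho$, $w_1$ is bounded below by a positive constant, and $|w-\sqrt{2\bar e}\,\mathbf i|\le C(|e-\bar e|+\varrho)$.

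**Step 1: The tilted generator.** Let
$$\tilde{\mathcal M}\varphi=\iint B\,\mathcal G\,e^{p\Delta+z_1}(\varphi'-\varphi).$$
The factor $e^{p\Delta}$ steers the energy, and $e^{z_1}$ steers the direction. Consider the convex function
$$(p,\xi)\mapsto|v|^{-a}\iint B\,\mathcal G\,(e^{p\Delta+\xi\cdot z}-1).$$
It is locally bounded, uniformly in $R$ and $t$, and it approaches $\Lambda(p,\Pi_v\xi)$ as $R,t\to\infty$. By convexity, the same two facts hold for its gradient.

We have $|\Pi_v\mathbf i|\le C\varrho$ and $(\Pi_v\mathbf i)_\perp=-w_1w_\perp/|w|^2$. By (2.7), there are $t_0=t_0(\varrho)$ and $c_\varrho>0$ such that, for $t\ge t_0$ and large $R$,
$$\begin{aligned}R^{-a}\big(e^{-pE-v_1}\mathcal Me^{pE+v_1}-\nu\big)&=-\sqrt{2e}\,\mathsf H(e,p)+O(\varrho),\\ R^{2-a}\tilde{\mathcal M}e&=-\sqrt{2e}\,\mathsf H_p(e,p)+O(\varrho),\\ R^{1-a}\frac{w_\perp}{|w_\perp|}\cdot\tilde{\mathcal M}w_\perp&\le-c_\varrho\qquad\text{if }|w_\perp|\ge\varrho.\end{aligned}\tag{5.3}$$
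For $t\le t_0$, the left sides are bounded. The domination in Lemma 2.3 also gives, at all times,
$$\iint B\,\mathcal G\,e^{p\Delta+z_1}(\Delta^2+\ell^2+\ell^3)\le CR^a.\tag{5.4}$$

**Step 2: The drift of $Z$.** Let $t\ge t_0$. Along the path,
$$R^{2-a}\frac{d\bar y}{dt}=\sqrt{2\bar e},\qquad R^{2-a}\frac{d\bar e}{dt}=-\sqrt{2\bar e}\,\mathsf H_p(\bar e,p).$$
By (5.3) and (5.4), the first two terms of $Z$ contribute at most $C(Z+\varrho^2+R^{-2})$ to $R^{2-a}(D+\tilde{\mathcal M})Z$.

The last two terms have Lipschitz second derivatives in $w$. Taylor's formula gives
$$R^{2-a}\tilde{\mathcal M}\big(\phi^3+(-w_1)_+^3\big)\le-c_\varrho R\phi^2+C_\varrho\phi+C_\varrho/R=O_\varrho(1/R).$$
Including the times $t\le t_0$, we obtain, for large $R$,
$$R^{2-a}(D+\tilde{\mathcal M})Z\le C(Z+\varrho^2)+C_\varrho R\,\mathbf 1_{t\le t_0}.$$
Let $\bar Z(t)$ solve the corresponding ordinary differential equation, with $\bar Z(0)=\varrho^2$. Since $R^{a-1}t_0\to0$, we have $\bar Z\le C\varrho^2\le\varrho$ on $[0,t_1]$.

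Put $\Theta=(\bar Z-Z)_+^3$. By convexity, everywhere in phase space,
$$(D+\tilde{\mathcal M})\Theta\ge3(\bar Z-Z)_+^2\,(D+\tilde{\mathcal M})(\bar Z-Z)\ge0.$$

**Step 3: The exponential factor.** Set $\Psi=\Theta\,\mathcal E$, where
$$\log\mathcal E=R^2\big(A+p(e-\bar e)\big)+v_1+C_0R^a\big(\varrho t+\min(t,t_0)\big).$$
Then
$$(D+\mathcal M-\nu)\Psi=\mathcal E\,(D+\tilde{\mathcal M})\Theta+\Theta\,(D+\mathcal M-\nu)\mathcal E.$$
On the support of $\Theta$ we have $|e-\bar e|\le C\varrho$, and (3.2) gives
$$R^{-a}D\log\mathcal E=\sqrt{2\bar e}\,\mathsf H(\bar e,p)+O(\varrho)+C_0(\varrho+\mathbf 1_{t\le t_0}).$$
By the first line of (5.3), property 1 holds for a large $C_0$ independent of $\varrho$.

On the support, $\log\mathcal E\le(A+C\varrho+o(1))R^2$, and differentiation costs only powers of $R$. This gives property 2 for small $\varrho$. On the set in property 3, $Z=o(1)$ and $\log\mathcal E=A(0)R^2+O(R)$. ∎

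### 5.3 End of the proofs of Theorems 1.3 and 1.4

Let $\varepsilon\le e_1$. On the support of $\Psi$ we have $e\ge e_1$. By (W1) and (W3),
$$\log W\ge(A+\beta e_1-C\varepsilon)R^2$$
there, with $C$ independent of $\varepsilon$. So $\Psi$ and its derivatives in property 2 are bounded by $\epsilon_RW$, where $\epsilon_R=e^{-(\beta e_1-C\varepsilon)R^2}$.

Treating short jumps as in (2.6) and long jumps by (2.5), we obtain
$$0\le(D+\mathcal M-\nu)\Psi\le C_\varepsilon\,\epsilon_R\langle v\rangle W\,\mathbf 1_{|x|\le CR^{3-a}}.$$
Now test (5.1) against $\Psi$. The term $\iint g_+(D+\mathcal M-\nu)\Psi$ is nonnegative. We bound the others by Cauchy-Schwarz, Lemma 2.2 and (5.2), using $g_-W\le e^{-E/2}$ for $e\ge e_\infty$:
$$\frac d{dt}\iint g\Psi\ge-R^C\epsilon_R\big(1+\|Wg_-\|_2+\|h\|_2\big).$$
By Propositions 4.1 and 5.2, the right side is at least $-e^{-\beta e_1R^2/2}$ when $\varepsilon$ is small and $R$ is large. Likewise, $\iint g_-\Psi\le e^{-\beta e_1R^2/2}$ at $t=0$.

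On the other hand, $A(0)=\bar e(0)/T$. So (H4) and property 3 give $\iint g_+\Psi\ge e^{-o(R^2)}$ at $t=0$. It follows that $\iint g\Psi\ge e^{-o(R^2)}$ at time $t_1\le R^{2-a}\tau$.

Since $A\le I_T(\tau,X)$, property 2 yields
$$\|g(t_1)\|_{L^2(|x|\ge(Y-\varepsilon)R^{3-a})}\ge\exp\big(-(I_T(\tau,X)+\varepsilon+o(1))R^2\big).$$
Apply this with $\theta X$ in place of $X$, where $\theta>1$, and with $Y\in(X,\theta X)$. Let $\varepsilon\to0$, and then let $\theta\to1$ using (3.3). This proves Theorem 1.3.

The lower bound in Theorem 1.4 follows from the case $(\tau,X)=(\tau_*,1)$, because $cR^{2-a}\tau_*=o(R^{3-a})$. ∎

## 6 Rate of acceleration in the reaction-transport equation

We prove Theorem 1.6 at time $R^2$, so that distances are of order $R^{3-a}$. Here $a>0$ and $\Upsilon=(r/C_1)^{1+s}$, where $C_1$ is (1.3) at $T=1$. We use the objects of Section 3 with $\lambda=0$ and with $T>1$ close to $1$.

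Since $f\le\mu$, test functions may grow like $e^{pE}$ with $p<1$, together with their derivatives.

**Step 1: Ahead of the front.** Let $\Upsilon<X<\xi$, and choose $T$ so that $J=C_TX^{n/(n+1)}>r$. Put
$$W_1=\exp\big(R^2\psi(x/R^{3-a},e)\big),\qquad W_0=W_1|_{v=0},\qquad\mathcal B=\{e\ge e_\infty,\ x\le(X+1)R^{3-a}\}.$$
Outside $\mathcal B$, we claim that $(v_1\partial_x+\mathcal L_\mu)W_1\le CW_0$. For bounded $v$, this follows from Lemma 2.1. For large $v$, the left side is nonpositive by Lemma 2.3:

- If $e\le\delta$, the slope is $\frac12$, and the transport term is at most $2k(2\delta)^s|v|^aW_1$.
- If $\delta\le e\le e_\infty$, we use (W2).
- If $e\ge e_\infty$, then $\psi_y=0$.

Also, $\int\mu W_1dv\le CW_0$ and $|v_1\partial_xW_0|\le CR^{a-1}W_1$. For small $\iota>0$, the function $\mathcal W=W_0+\iota W_1$ therefore satisfies
$$(v_1\partial_x+\mathcal L_\mu)\mathcal W+r\int\mu\mathcal W\,dv\le(r+\varepsilon+o(1))\,\mathcal W\qquad\text{outside }\mathcal B.$$

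Test (1.6) against $\chi(x)e^{-\theta x}\mathcal W$, where $\chi=0$ for $x\le-1$ and $\chi=1$ for $x\ge0$. Since $f\le\mu$, the initial datum, the set $\mathcal B$ and the derivative of $\chi$ contribute at most $e^{(\varepsilon+o(1))R^2}$. The error from $e^{-\theta x}$ disappears as $\theta\to0$, as one sees by splitting at $|v|=\theta^{-1/2}$.

Gronwall's lemma and (W3) give
$$\int_{x\ge XR^{3-a}}\rho(R^2,x)\,dx\le e^{(r-J+3\varepsilon+o(1))R^2}.$$
For small $\varepsilon$, monotonicity in $x$ implies $\rho(R^2,\xi R^{3-a})\to0$.

**Step 2: Seeding.** Let $\max(\xi,0)<\xi_1<\xi_2<\xi_3<Y<X<\Upsilon$, and choose $T$ so that $TJ<r$. Lemma 5.3 holds, with the same proof, for $\mathcal M=\mathcal L_\mu$, $\nu=0$ and $x\in\mathbb R$.

The reaction term is nonnegative, so $\iint f\Psi$ is nondecreasing. Its initial value is at least
$$e^{(A(0)-\bar e(0)-o(1))R^2}\ge e^{-((T-1)J+o(1))R^2}.$$
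Hence, for $t_1-1\le t\le t_1$, the mass of $f$ in $|x-YR^{3-a}|\le2\varepsilon R^{3-a}$ is at least $e^{-(TJ+2\varepsilon)R^2}$. Since $a>0$, we have $t_1=o(R^2)$.

**Step 3: Growth.** Let $\chi(v)=(1-\iota e^{E/2})_+^3$. By Lemmas 2.1 and 2.3, $\mathcal L_\mu e^{E/2}\le C$. By convexity, for small $\iota$ we have $\mathcal L_\mu\chi\ge-\varepsilon$, and also $\int\mu\chi\ge1-\varepsilon$. Let $N$ bound $|v|$ on the support of $\chi$.

Take a smooth nonincreasing $\zeta_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\zeta(t,x)=\zeta_0\big(|x-YR^{3-a}|-2\varepsilon R^{3-a}-Nt\big).$$
Then $\chi D\zeta\ge0$. For small $\varepsilon$ and $t\le R^2$, the support of $\zeta$ lies in $x>\xi_3R^{3-a}$. The quantity $M=\iint f\zeta\chi$ satisfies
$$\frac{dM}{dt}\ge\int\rho\,\zeta\,\big(r(1-\varepsilon)-\varepsilon-r\rho\big)\,dx.$$
Suppose that $\rho(t,\xi_3R^{3-a})\le\varepsilon$ for all $t\le(1-\varepsilon)R^2$. Then
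$$\frac{dM}{dt}\ge(r-C\varepsilon)\int\rho\zeta\ge(r-C\varepsilon)M.$$
By Step 2, $M$ would reach $e^{(r-TJ-C\varepsilon)R^2}$, which contradicts $M\le CR^3$. So at some time $t_2\le(1-\varepsilon)R^2$, we have $\rho\ge\varepsilon$ on $x\le\xi_3R^{3-a}$.

**Step 4: Saturation.** For $j=1,2$, let $[\,\cdot\,]_j$ denote the average in $x/R^{3-a}$ against a smooth probability density supported in $(\xi_j,\xi_{j+1})$. Integrating (1.6) and using $f\le\mu$ gives
$$\frac d{dt}[\rho]_j=r[\rho(1-\rho)]_j+O(R^{a-3}).$$
Thus $[\rho]_2\ge\varepsilon/2$ on $[t_2,R^2]$. By monotonicity, $\rho\ge\varepsilon/2$ on the first window, so
$$\frac d{dt}[\rho]_1\ge\frac{r\varepsilon}2\big(1-[\rho]_1\big)-o(1).$$
Hence $\rho(R^2,\xi R^{3-a})\ge[\rho]_1(R^2)\to1$. ∎

## Appendix A. Existence of hot spots

We prove Proposition 1.2. Put $\mathsf f=\mu^{-1/2}g$. By compactness of the spatial support, $\mathsf f_0$ is also small in $L^2_vL^1_x$.

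**Step 1: Property (H1).** For $n>1$, we use [19, Theorems 1.1 and 1.2]. They state that data small in $L^2_vL^1_x$, and in a Sobolev space of high enough order and polynomial weight, give a global solution $F\ge0$. They also bound $\|\langle v\rangle^{22}\mathsf f(t)\|_{H^6}$ by $C\varepsilon_0(1+t)^{-3/4}$.

For $n=1$, we use [20, Theorem 1.1] with two equal species. The electric field then vanishes, and the system is (1.1) after rescaling $(t,x)$. That theorem gives a global solution $F\ge0$ with $\|\mathsf f(t)\|_2\le C\varepsilon_0(1+t)^{-3/4}$. It also bounds the higher weighted Sobolev norms uniformly in time, by quantities that tend to $0$ with the data. Interpolation gives the rate $(1+t)^{-2/3}$ for $\|\langle v\rangle^{22}\mathsf f(t)\|_{H^6}$.

In both cases, Sobolev embedding yields (H1), with a constant that tends to $0$ with $\varepsilon_0$.

**Step 2: Property (H2).** We use a barrier argument in the spirit of [9, 13]. For $\iota\in(0,1)$, let $M=e^{-E/T}+\iota e^{-E/4}$. Constants below do not depend on $\iota$.

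By Lemma 2.3, $Q(\mu,M)\le-c_0|v|^aM$ for $|v|\ge v_0$, with some $c_0>0$. Conservation of energy gives $MM_*\le3M'e^{-E'_*/4}$. So whenever $|g|\le\delta M$, part 2 of Lemma 2.1 and Lemma 2.2, applied with $\Phi=-\log M$, give
$$|Q(g,M)|\le C\delta\langle v\rangle^aM,\qquad|Q(g,\mu)|\le C\delta\langle v\rangle^{-4}M.$$
Fix $\delta$ small and $v_0$ large. For small $\varepsilon_0$, we have $g<\delta e^{-E/T}$ when $t=0$ or $|v|\le v_0$. Since $T>1$, we also have $g_-\le\min(\mu,\|g\|_\infty)\le\delta e^{-E/T}$ everywhere.

By (H1), $g/M\to0$ as $|x|+|v|\to\infty$, locally uniformly in time. If $g$ ever reaches $\delta M$, there is therefore a first contact point. At that point $|v|>v_0$ and $Dg\ge0$, and $Q(F,g)\le\delta Q(F,M)$ by (2.3). Hence
$$0\le Q(F,g)+Q(g,\mu)\le\delta M\big(-c_0|v|^a+C\delta|v|^a+C|v|^{-4}\big)<0,$$
a contradiction. Letting $\iota\to0$ gives $g\le\delta e^{-E/T}$, which implies (H2). ∎
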